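\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\eps}{\epsilon}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sC}{\mathsf{C}}

\begin{document}

\title{Distance Sketches and Breadth-First Search Require\\ $n^{1+\Omega(1)}$ Messages in Distributed Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How many messages must a network send in order to learn its own distances? We study this question in the CONGEST model, with every node initially knowing the identifiers of its neighbors (the $\mathrm{KT}_1$ assumption). In this model a minimum spanning tree can be built with $\tilde O(n)$ messages, however dense the network is. It has been open whether the same is possible for a breadth-first search tree. Nothing ruled it out for distance sketches of logarithmic stretch either, whose total size is only $\tilde O(n)$.

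We show that both are impossible. Every randomized algorithm that runs in polynomially many rounds and computes distance sketches of stretch $\alpha\le n^{1/110}$ sends $\Omega(n^{13/12}/(\alpha^9\log n))$ messages. This holds in unweighted networks, for sketches of any size, and with no restriction on how identifiers are used. The same bound applies to breadth-first search trees, to sparse spanners, and even to estimating a single distance. Thus $\tilde O(n)$ messages force polynomial stretch. We also deduce that no minimum spanning tree algorithm achieves $\tilde O(n)$ messages and $\tilde O(D+\sqrt n)$ rounds simultaneously.
\end{abstract}

\section{Introduction}

Distances between nodes are needed for routing, for locating nearby resources, and for building overlays. A large network cannot afford to store all of them, so it stores a short \emph{sketch} at each node and estimates a distance from the sketches of its two endpoints. The worst-case approximation factor is called the \emph{stretch}. Thorup and Zwick~\cite{TZ05} showed that sketches of size $\tilde O(n^{1/k})$ suffice for stretch $2k-1$. In particular, logarithmic stretch needs only $\tilde O(n)$ bits in the whole network.

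Das Sarma, Dinitz, and Pandurangan~\cite{DDP11} asked how many rounds and messages the network needs in order to compute such sketches itself. In their model messages have $O(\log n)$ bits and each node starts with the identifiers of its neighbors. Their algorithm takes $O(kn^{1/k}S\log n)$ rounds and $O(kn^{1/k}S|E|\log n)$ messages, where $S$ is the shortest-path diameter. The number of rounds has since been studied from both sides~\cite{LP13,IW14,EN16}. Much less is known about the number of messages.

One might expect that every edge has to be used, since any edge could be a shortcut between distant parts of the network. In this model that argument fails. An edge is known to both endpoints, so when a set of nodes add up hashes of their edges, the internal edges cancel. King, Kutten, and Thorup~\cite{KKT15} used this to build a minimum spanning tree (MST) with $\tilde O(n)$ messages. Whether a breadth-first search (BFS) tree can also be built with $\tilde O(n)$ messages, in any polynomial number of rounds, is posed as an open question in~\cite{DPRS24} and again in~\cite{DMP26}. We show that it cannot, and that even very coarse distances cost polynomially more than spanning trees.

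\subsection{Our Contributions}

The model is defined in Section~\ref{sec:model}. In Section~\ref{sec:main} we construct a random network to which a long shortcut can be added without being noticed by any protocol that communicates little. In Section~\ref{sec:messages} we derive our main result.

\begin{theorem}\label{thm:distance}
Let $1\le\alpha\le n^{1/110}$. Suppose that a randomized algorithm uses $\mu$ messages and $n^{O(1)}$ rounds to compute any one of the following in unweighted $n$-node networks:
\begin{enumerate}
\item distance sketches of stretch $\alpha$, of any size;
\item an $\alpha$-approximation of the distance between two given nodes;
\item a spanning tree that preserves distances from a given root within a factor $\alpha$;
\item an $\alpha$-spanner with at most $\mu$ edges.
\end{enumerate}
Then $\mu=\Omega\bigl(n^{13/12}/(\alpha^9\log n)\bigr)$.
\end{theorem}

So a BFS tree requires $\Omega(n^{13/12}/\log n)$ messages, stretch $n^{o(1)}$ requires $n^{13/12-o(1)}$ messages, and $\tilde O(n)$ messages cannot achieve stretch $n^{1/110}$. Some limit on the running time is necessary: with exponentially many rounds, silence can carry information, and every problem can be solved with $\tilde O(n)$ messages~\cite{Rob21}.

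An MST can be computed with $\tilde O(n)$ messages, or in $\tilde O(D+\sqrt n)$ rounds, where $D$ is the hop-diameter. Gmyr and Pandurangan~\cite{GP18} asked whether one algorithm can do both; see also~\cite{DPRS24}. In Section~\ref{sec:mst} we use the same construction to answer this question.

\begin{theorem}\label{thm:mst}
For infinitely many $n$, every randomized MST algorithm that uses at most $n^{1+1/250}$ messages needs $\Omega(n^{1/2+1/250})$ rounds on $n$-node networks with $D=O(\sqrt n)$.
\end{theorem}

\section{Related Work and Model}

\subsection{Related Work}

Awerbuch, Goldreich, Peleg, and Vainish~\cite{AGPV90} proved an $\Omega(|E|)$ message bound for broadcast algorithms that may only compare identifiers. The algorithm of~\cite{KKT15} shows that this bound fails for general algorithms. Tradeoffs between time and messages were then developed in~\cite{GK18,GP18} and recently improved for MST in~\cite{IKM26}.

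The closest earlier result is due to Robinson~\cite{Rob21}. He showed that computing a $(2t-1)$-spanner with $n^{1+1/t+O(1/t^2)}$ edges in polynomial time takes $\tilde\Omega(n^{1+1/(2t)}/t^2)$ bits. His proof charges the nodes for learning their part of the output, and the bound becomes near-linear at logarithmic stretch. Our bound remains polynomially superlinear for polynomial stretch, and comes from a problem with a one-bit answer. Lower bounds for BFS are also known when each node sends just one message to a referee~\cite{Rob23}. We allow unrestricted interaction.

Message bounds for hard optimization problems have been obtained from two-party communication complexity~\cite{DPP24}. That approach cannot give Theorem~\ref{thm:distance}: however the nodes are split between two parties, they can run a BFS with $O(n\log n)$ bits. We work in the many-party coordinator model~\cite{PVZ12,BEO13}. The difficulty here is that the input of each player is completely determined by the inputs of the others.

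We borrow several ideas. A chain of dense layers with one long edge is a hard example in the work of Filtser, Kapralov, and Nouri on spanners from linear sketches~\cite{FKN21}. The first step of Lemma~\ref{lem:decouple} is the conditioning argument of Montanari~\cite{Mon08} and Raghavendra and Tan~\cite{RT12}. Our use of repeated identifiers is related to the crossing argument of~\cite{AGPV90}. The removal of silent rounds in Lemma~\ref{lem:simulate} follows Pandurangan, Peleg, and Scquizzato~\cite{PPS16}.

\subsection{Model and Notation}\label{sec:model}

The network is a connected undirected graph on $n$ nodes with distinct identifiers (IDs) from $[n^2]$. A node knows $n$, its own ID, the IDs of its neighbors, and the weights of its edges if there are any. In each synchronous round it may send $O(\log n)$ bits to each neighbor. Local computation is free, and we allow shared randomness. An algorithm \emph{uses $\mu$ messages and $T$ rounds} if on every input, with probability at least $2/3$, it stops within both bounds with a correct output. An estimate of $d(u,v)$ has stretch $\alpha$ if it lies in $[d(u,v),\alpha\, d(u,v)]$.

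In the \emph{coordinator model}, each node is a player who knows its ID and the set of its neighbors' IDs. The nodes also have \emph{names}, which specify their places in our construction. The coordinator knows the ID of every name, but no edges. It repeatedly chooses a player, sends it one bit, and receives one bit in reply. Finally it outputs a bit. Protocols are deterministic and defined on all inputs, and their \emph{cost} is the maximum number of exchanges.

Let $\Pi$ be the transcript and $\Pi_w$ the sequence of exchanges with $w$. Given $\Pi_w$ and the ID of $w$, we say that $w$ \emph{accepts} a set of neighbor IDs if, on that input, it would give the replies in $\Pi_w$ to the queries in $\Pi_w$. For fixed IDs, a graph produces $\Pi$ if and only if every player accepts its neighbor set. This is the usual rectangle property.

Logarithms are binary. We write $\Ent$ for entropy and $\KL$ for divergence. We use the chain rule, Pinsker's inequality, and the fact that divergence from a product law is at least the sum of the divergences of the marginals~\cite{CT06}. For $0\le f\le1$ we also have
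\begin{equation}\label{eq:hell}
\bigl|\sqrt{\E_Pf}-\sqrt{\E_Qf}\bigr|\le\|\sqrt P-\sqrt Q\|_2\le\sqrt{\KL(P\|Q)}.
\end{equation}
Two laws are \emph{$\delta$-close} if their total variation distance is at most $\delta$. Closeness is preserved by taking marginals and by adding a variable drawn from the same conditional law. If two joint laws are $\delta$-close, their conditional laws are $2\delta$-close on average.

For $p,q\ge0$ let $\Delta(p,q)=1-\min(p,q)/\max(p,q)$, with $\Delta(0,0)=0$. This is a metric bounded by $1$. For $q>0$ it satisfies $1-\min(1,p/q)\le\Delta(p,q)\le|p/q-1|$.

\section{Hiding a Shortcut}\label{sec:main}

\subsection{The Construction}

Let $n$ be large and let $L$ be even, with $4\le L\le n^{1/100}$. Let $\gamma>0$ be a small absolute constant, to be chosen at the end. Constants in $O(\cdot)$ do not depend on $\gamma$. Set
\[
\eps=\frac{\gamma}{L^3},\qquad B=\left\lfloor\Bigl(\frac{\eps n}{6L^3}\Bigr)^{1/12}\right\rfloor,\qquad b=\frac{\eps^2B}{L},
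\]
and let $N$ be the largest multiple of $B^3$ that is at most $n/(3L)$. For large $n$ and some $c=c(\gamma)>0$,
\begin{equation}\label{eq:param}
b\ge\log(n+1),\qquad N\ge\frac{n}{6L}\ge\frac{L^2B^{12}}{\eps},\qquad \frac{bN}{4}\ge\frac{c\,n^{13/12}}{L^9}.
\end{equation}

There are $L$ layers. Each has $N$ \emph{anchors}, $N$ \emph{relays}, and $N$ \emph{terminals}. The relays and terminals of a layer are divided into \emph{pods}, each with $B^3$ relays and $B^3$ terminals. We place potential edges, called \emph{slots}, as follows.
\begin{enumerate}
\item Every anchor has a slot to every relay in its layer.
\item Every relay has a slot to every terminal in its pod.
\item For $k<L$, every terminal in layer $k$ gets $B$ right half-slots, and every terminal in layer $k+1$ gets $B$ left half-slots. A uniformly random perfect matching of right to left half-slots gives the slots of \emph{gap $k$}. Parallel slots are allowed.
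\end{enumerate}
Each slot has an independent fair \emph{coin}. Two nodes are adjacent if a slot between them has coin $1$. The first anchors of layers $1$ and $L$ are the \emph{entry port} and the \emph{exit port}. The remaining $n-3LN$ nodes are leaves attached to the entry port. The IDs are a uniformly random injection into $[n^2]$.

Call this random graph $G^-$. Let $G^+$ be $G^-$ with one more edge, between uniformly random terminals of layers $1$ and $L$. In $G^-$ the ports are at distance at least $L+3$. With probability $1-n^{-\omega(1)}$, both graphs are connected and the ports are at distance $5$ in $G^+$. Indeed, an anchor and a terminal of the same layer have no common neighbor with probability only $(3/4)^{B^3}$, and isolated relays and empty gaps are still less likely.

The idea of the proof is as follows. An edge across a gap is an ordinary edge, and we show that it can be switched on or off without changing the transcript if some other coins are reset. Suppose that IDs could be repeated, with a terminal $u$ in every odd layer and a terminal $v$ in every even layer. Make $u$ and $v$ see each other across gaps $1,3,\dots,L-1$, and then apply the reverse operation across gaps $2,4,\dots,L-2$. Every middle copy ends as it began, while the first sees $v$ and the last sees $u$. This is exactly the shortcut.

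IDs cannot really be repeated. However, anchors see only relays, so they cannot see a repetition among terminals. We use this to build a fictitious distribution with repeated IDs in which each pair of consecutive layers looks real, and so does the pair of layers $1$ and $L$.

\subsection{Sampling the Network}

Fix a protocol of cost at most $bN/4$, and run it on $G^-$. Encode $\Pi_w$ by a prefix-free code with three bits per exchange and one final bit. If a node $w$ is uniform among the anchors, relays, or terminals of a layer, independently of the network, then
\begin{equation}\label{eq:budget}
\Ent(\Pi_w)\le\E[\text{code length of }\Pi_w]\le 3b/4+1\le b.
\end{equation}

We use three kinds of samples. The integers $a_k<B$ and $K_k<B^3$ will be fixed in Lemma~\ref{lem:balance}.
\begin{itemize}
\item An \emph{arm} in layer $k$ is a uniform terminal of that layer, with a uniform list of $a_k$ distinct relays from its pod.
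\item A \emph{link} at gap $k$ is a uniform slot of that gap, with each endpoint extended to an arm in the same way.
\item A \emph{frame} consists of a uniform list $Q_k$ of $K_k$ distinct anchors from each layer $k$, and $B^4$ independent links at each gap.
\end{itemize}
Given the slots, all samples are independent of each other and of the coins and IDs. Every sampled node satisfies~\eqref{eq:budget}.

The \emph{record} of a sample lists the names, IDs, and neighbor ID sets of its nodes. For a link, the coin of the link slot is listed separately, and this slot is ignored in the neighbor sets. The \emph{view} of a sample is its record together with the transcripts of its nodes.

A \emph{batch} consists of a frame, one further arm in each layer, and one further link at each gap. Choose $j$ uniformly from $\{0,\dots,B^2-1\}$. Let $W_0$ consist of $j$, the IDs of all non-terminals, and the views of $j$ independent batches.

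In \emph{experiment $0$} we sample $W_0$, a new frame, and a new arm in each layer. \emph{Experiment $k$}, for $1\le k<L$, is the same except that the arms in layers $k$ and $k+1$ form a link. We call these the \emph{test arms} and the \emph{test link}, and write $x$ for the coin of the test link's slot. From now on ``the frame'' means the new frame. Let $W$ consist of $W_0$, the lists $Q_k$ of the frame, and the names of the nodes in the test arms.

An outcome is \emph{clean} if the nodes of the frame and of the test arms are all distinct, and none is sampled in $W_0$. Two arms not in the same link share a node with probability $O(B^2/N)$. The frame and the test arms account for $O(LB^4)$ arms, and $W_0$ for $O(LB^6)$. Counting anchors as well, an outcome is unclean with probability
\[
O(L^2B^{12}/N+LB^8/N)=O(\eps).
\]

For an arm in layer $k$, let $z$ be the vector of coins between its terminal and its relays. Let $y$ be the matrix of coins between its relays and $Q_k$. Its \emph{state} $\sigma$ is its view with the contributions of $z$ and $y$ deleted, and without any link coin. We write $\sigma_k,y_k$ for the test arm in layer $k$, and $\mathbf y=(y_1,\dots,y_L)$.

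Suppose we are given $W$, a state $\sigma$, and a \emph{partner} ID. Let $\lambda^0(y)$ be the number of vectors $z$ for which all nodes of the arm accept. Define $\lambda^1(y)$ in the same way, but with the partner added to the terminal's neighbor set. For $i\in\{0,1\}$ put
\[
\Lambda^i=\sum_y\lambda^i(y),\qquad \nu^i(y)=\lambda^i(y)/\Lambda^i,
\]
taking $\nu^i$ uniform if $\Lambda^i=0$. Subscripts will indicate the layer. In a link, each terminal is the partner of the other.

The \emph{coins of a link} are the coin of its slot and the coins $z,y$ of both arms. Let $F$ be the view of the frame with the contributions of its links' coins and of $\mathbf y$ deleted. For a clean outcome, let $h(\mathbf y)$ be the number of settings of the frame links' coins that all nodes of the frame accept, when the test arms have matrices $\mathbf y$. Otherwise let $h=1$. The function $h$ is determined by $(W,F)$.

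\subsection{Switching an Ordinary Edge}

We first show that an arm has about as many accepted settings with its partner as without it.

\begin{lemma}\label{lem:balance}
The numbers $a_k$ and $K_k$ can be chosen so that, in every experiment $k\ge1$, both arms of the test link satisfy $\E\,\Delta(\Lambda^0,\Lambda^1)=O(\eps)$.
\end{lemma}
\begin{proof}
Let $w$ be a uniform terminal, or a uniform relay, of a given layer. Put $T=B$ in the first case and $T=B^3$ in the second. The \emph{downward} slots of a terminal are those to relays, and the downward slots of a relay are those to anchors. There are at least $2T$ of them. The other slots of $w$ form \emph{groups} of size $T$: one per adjacent gap for a terminal, and a single one for a relay.

For distinct slots $e_1,\dots,e_t,e$ at $w$, let $Z_i$ count the settings of the coins of $e_1,\dots,e_t$ that $w$ accepts when $e$ has coin $i$ and all other coins keep their actual values. Put $\eta=\Delta(Z_0,Z_1)$. We claim that for some $t<T$, if $e_1,\dots,e_t$ are random downward slots and $e$ is a random slot in any specified group, then
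\begin{equation}\label{eq:eta}
\E\,\eta^2=O(b/T).
\end{equation}

\emph{First let $e$ be downward too.} Choose distinct random downward slots $e_1,\dots,e_T$, with coins $c_1,\dots,c_T$. Condition on the slots, the IDs, these choices, all other coins, and $\Pi_w$. By~\eqref{eq:budget}, the conditional entropy of $(c_1,\dots,c_T)$ is at least $T-b$. Let $p_t$ be the law of $c_{t+1}$ given also $c_{t+2},\dots,c_T$. Let $q_t(i)=Z_i/(Z_0+Z_1)$ for $e=e_{t+1}$.

The product $\prod_{t<T}q_t(c_{t+1})$ telescopes to the reciprocal of the number of accepted settings of all $T$ coins. It is therefore at least $2^{-T}$, and so
\[
\sum_{t<T}\E\,\KL(p_t\|q_t)\le b,\qquad \sum_{t<T}\E\,\KL(p_t\|\text{fair coin})\le b.
\]
Since $\eta\le4|q_t(1)-1/2|$, Pinsker's inequality gives a $t$ with $\E\,\eta^2=O(b/T)$. Fix this $t$.

\emph{Now move $e$ to a group.} Condition on the slots, $w$, and $e_1,\dots,e_t$. We discard the event that $w$ has parallel slots, which has probability $O(B^2/N)=O(b/T)$. The \emph{label} of a slot at $w$ is its coin and the ID at its other end. Let $Y$ consist of the ID of $w$, the labels of $e_1,\dots,e_t$, and the unordered set $\mathcal S$ of the remaining $m\le n$ labels. Then $\eta$ is a function of $Y$, $\Pi_w$, and the label of $e$. Given $Y$, the elements of $\mathcal S$ are placed on the remaining slots uniformly at random.

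Take any fixed set of $r\ge T$ remaining slots, and let $A\subseteq\mathcal S$ be its labels. The law of $A$ given $(Y,\Pi_w)$ has expected divergence at most $b$ from a uniform $r$-subset. A uniform $r$-subset has density at most $m+1$ relative to including each label independently with probability $r/m$. Write $\pi_s=\Pr[s\in A\mid Y,\Pi_w]$. Then
\[
\E\sum_{s\in\mathcal S}\pi_s\log\frac{\pi_s}{r/m}
\le\E\sum_{s\in\mathcal S}\KL\bigl(\mathrm{Ber}(\pi_s)\,\|\,\mathrm{Ber}(r/m)\bigr)
\le b+\log(n+1)\le2b.
\]
The first inequality follows from the log-sum inequality and $\sum_s\pi_s=r$. Dividing by $r$, we see that the label of a uniform slot in the set has expected divergence at most $2b/T$ from the uniform law on $\mathcal S$. This applies both to the remaining downward slots and to a group. Two applications of~\eqref{eq:hell}, with $f=\eta^2$, now prove~\eqref{eq:eta}.

Let $a_k$ and $K_k$ be the values of $t$ obtained for the terminals and the relays of layer $k$, respectively. Consider an arm of the test link. Let $Z_i$ be the counts for its terminal, with $e$ the link slot. Let $Z^{(r)}_i$ be the counts for its $r$th relay, with $e$ the slot to the terminal. Then $\Lambda^i$ is a sum of $Z_i$ terms, each of the form $\prod_rZ^{(r)}_{z_r}$. Bounding each factor by its smaller and its larger value gives
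\[
\Delta(\Lambda^0,\Lambda^1)\le\Delta(Z_0,Z_1)+\sum_r\Delta\bigl(Z^{(r)}_0,Z^{(r)}_1\bigr).
\]
By~\eqref{eq:eta}, the expectation is $O(\sqrt{b/B}+B\sqrt{b/B^3})=O(\eps)$.
\end{proof}

Next we show that the frame does not notice the change. The reason is that its anchors send too few bits to constrain each of $B^4$ links.

For layers $k<l$, let $X_{k,l}$ consist of $W,F,\sigma_k,\sigma_l$, and the matrices $y_r$ with $r\notin\{k,l\}$. Define a law $\cL_k$ as follows. Take $X_{k,k+1}$ from experiment $k$, and then independently draw $y_r^i\sim\nu_r^i$ for $r\in\{k,k+1\}$ and $i\in\{0,1\}$. Let $\mathbf y^i$ be $\mathbf y$ with $y_k^i,y_{k+1}^i$ in positions $k,k+1$.

\begin{lemma}\label{lem:switch}
For every $1\le k<L$:
\begin{enumerate}
\item[(a)] For $i\in\{0,1\}$, the law of $(X_{k,k+1},y_k,y_{k+1})$ in experiment $k$ given $x=i$ is $O(\eps)$-close to the law of $(X_{k,k+1},y_k^i,y_{k+1}^i)$ under $\cL_k$.
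\item[(b)] Under $\cL_k$ we have $\E\,\Delta(h(\mathbf y^0),h(\mathbf y^1))=O(\eps)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call the coins of the frame links and of the test link \emph{free}. Let $\Phi$ consist of the slots, IDs, sampling choices, and all other coins. We discard unclean outcomes. Given $\Phi$, the free coins are uniform on $\{0,1\}^f$ for some $f$. For a transcript $\Pi$, let $A_\ell$ be the set of settings of link $\ell$ accepted by that link's nodes. Let $P\subseteq\prod_\ell A_\ell$ be the set of settings that produce $\Pi$. Let $\tau$ be the concatenated codes of the transcripts of the frame's anchors.

Two different transcripts with the same $\tau$ have disjoint sets $\prod_\ell A_\ell$. To see this, consider their first difference. It is a reply of some player $w$ after identical histories. This player is not an anchor of the frame, since $\tau$ is the same. Its input must depend on the free coins, so it belongs to a link. No input of $w$ is accepted under both transcripts, which proves disjointness.

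Kraft's inequality now gives $\sum_\Pi2^{-|\tau|-f}\prod_\ell|A_\ell|\le1$. The probability of $\Pi$ is $2^{-f}|P|$. By Jensen's inequality and~\eqref{eq:budget},
\[
\E\log\frac{\prod_\ell|A_\ell|}{|P|}\le\E|\tau|\le LB^3b.
\]
Given $(\Phi,\Pi)$, the free coins are uniform on $P$. The logarithm above is their divergence from the uniform law on $\prod_\ell A_\ell$, so it is at least the sum of the divergences of the individual links. The $B^4+1$ links at gap $k$ are exchangeable. Hence the expected divergence of the test link is at most $LB^3b/B^4=\eps^2$.

Project onto $(x,y_k,y_{k+1})$. The true conditional law becomes $\pi$, and the uniform law on accepted settings becomes $\rho$, where
\[
\pi\propto\lambda_k^x(y_k)\,\lambda_{k+1}^x(y_{k+1})\,h(\mathbf y),\qquad
\rho\propto\lambda_k^x(y_k)\,\lambda_{k+1}^x(y_{k+1}).
\]
These are $O(\eps)$-close on average. Both are functions of $X_{k,k+1}$, which is a function of $(\Phi,\Pi)$. Thus $\pi$ is also the true law given $X_{k,k+1}$. By Lemma~\ref{lem:balance}, $\rho$ is on average $O(\eps)$-close to the law $\rho'$ that draws a fair $x$ and then draws from $\nu_k^x\otimes\nu_{k+1}^x$. Conditioning on the fair bit $x$ gives (a).

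For (b), let $\bar h=\E_\rho h$, so that $\pi=\rho h/\bar h$. Then
\[
\E_\rho\,\Delta(h,\bar h)\le\E_\rho|h/\bar h-1|=\|\pi-\rho\|_1.
\]
Replacing $\rho$ by $\rho'$ gives $\E\,\Delta(h(\mathbf y^i),\bar h)=O(\eps)$ for both values of $i$. The triangle inequality gives (b).
\end{proof}

\subsection{Removing Interaction}

The coordinator can make the transcripts of different nodes depend on each other. The next lemma shows that, for our samples, $W$ accounts for almost all of this dependence. Let $P_W$ be the law of $W$ in experiment $0$.

\begin{lemma}\label{lem:decouple}
There are conditional laws $\sA_k(\sigma_k,y_k\mid W)$, $\sA_{k,k+1}(x,\sigma_k,y_k,\sigma_{k+1},y_{k+1}\mid W)$, and $\sC(F\mid W,\mathbf y)$ with the following properties. Under each $\sA$, for every $W$, the IDs of the arms' terminals, the matrices $y$, and the bit $x$ (if present) are independent and uniform. Moreover:
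\begin{enumerate}
\item[(a)] In experiment $0$, the law of $(W,(\sigma_k,y_k)_{k\le L},F)$ is $O(\eps)$-close to the following. Draw $W\sim P_W$, draw the arms independently from the $\sA_k$, and draw $F$ from $\sC$.
\item[(b)] The same holds in experiment $k$, with $x$ and the arms $k,k+1$ drawn together from $\sA_{k,k+1}$.
\item[(c)] The law of $(W,(\sigma_r,y_r)_{r\le L},F)$ in experiment $k$ given $x=0$ is $O(\eps)$-close to its law in experiment~$0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Sample $W_0$ and one new batch. Call the $2L-1$ arms and links outside its frame the \emph{units}. Each experiment is obtained by keeping the frame and some of the units.

\emph{Step 1: transcripts.} For a unit $U$, let $H_j$ be the entropy of its transcripts given its record, the non-terminal IDs, and the views of $j$ batches. By~\eqref{eq:budget}, $H_0\le2Bb$. Samples are independent given the slots, coins, and IDs, so the rest of the batch of $U$ is distributed like part of a $(j+1)$st batch. Conditioning also on the rest of the batch therefore lowers $H_j$ by at most $H_j-H_{j+1}$. The average of this difference over $j$ is at most $2b/B$.

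Now replace the transcripts of each unit by an independent draw from their conditional law given $W_0$ and the record of that unit. By the chain rule, the true joint law has divergence at most $4Lb/B=4\eps^2$ from the modified one. Thus the two are $O(\eps)$-close.

\emph{Step 2: records.} Let $R$ be the list of records of the units. Let $\Theta$ be the transcripts in $W_0$ and in the view of the frame, and let $Y$ be the rest of these two objects. The \emph{footprint} of an arm is the set of terminals that lie in its pod or share a slot with its terminal, not counting its link slot. It has $O(B^3)$ elements and meets $O(B)$ pods.

Define an ideal law $\varphi(R\mid Y)$ as follows. Choose the names in all arms independently, including the two arms of a link. Give each arm its own footprint, with distinct terminals at the ends of its gap slots. Give all footprint terminals independent uniform IDs from $[n^2]$. Toss fresh coins for all slots at the units' nodes, except that a coin to an anchor recorded in $Y$ is read from that anchor's record.

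We claim that drawing $R$ from $\varphi$ changes the law of $(Y,\Theta,R)$ by $O(\eps)$. Take $B^8$ independent samples $R_1,R_2,\dots$ of $R$ from the same network. A batch has $O(LB^5)$ nodes, so $\Ent(\Theta\mid Y)=O(LB^7b)$. By the chain rule, some $m\le B^8$ satisfies
\[
\mathrm I(R_m;\Theta\mid Y,R_1,\dots,R_{m-1})=O(Lb/B)=O(\eps^2).
\]
It therefore suffices to show that the law of $R_m$ given $(Y,R_1,\dots,R_{m-1})$ is on average $O(\eps)$-close to $\varphi(\cdot\mid Y)$. The claim then follows by dropping $R_1,\dots,R_{m-1}$.

These conditioning variables involve $A=O(LB^8)$ arms and no transcripts. They are determined by revealing the non-terminal IDs, the sampling choices, the slots and coins at sampled nodes, and the IDs in the footprints. Continue by revealing the arms of $R_m$ one at a time, and their slots one at a time, with a link slot last. Only $O(AB)$ of the $NB$ half-slots on either side of a gap are ever used. So the terminal at the end of a newly revealed slot is $O(A/N)$-close to uniform.

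The pod of a new arm meets an earlier footprint with probability $O(AB\cdot B^3/N)$. One of its gap slots leads to a previously seen terminal with probability $O(B\cdot AB^3/N)$. Summed over $O(L)$ arms, all these errors are $O(L^2B^{12}/N)=O(\eps)$. If there is no such collision, the coins are distributed as in $\varphi$. There are $O(LB^3)$ new IDs, each uniform among the unused values and hence $(1/n)$-close to uniform on $[n^2]$. This proves the claim.

\emph{Step 3: parts (a) and (b).} Make the replacements of Steps 1 and 2. In the resulting law, the views of the test arms depend on the frame only through the lists $Q_k$ and the matrices $\mathbf y$. So, given $(W,\mathbf y)$, the variable $F$ is independent of these views and of $x$. Also, $(W,\mathbf y,F)$ now has the same law in all experiments. Let $\sC$ be this common conditional law of $F$.

To find the law of the variables other than $F$, repeat Steps 1 and 2 with the frame omitted, and choose the lists $Q_k$ independently. Then $W$ has law $P_W$ and the units are independent given $W$. Let the $\sA$'s be their conditional laws. The definition of $\varphi$ gives the required uniformity, unless some $Q_k$ contains an anchor sampled in $W_0$. This has probability $O(\eps)$, and for such $W$ we choose arbitrary laws with the required uniformity.

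\emph{Step 4: part (c).} Attach each coin of gap $k$ to its right half-slot. Reveal everything except the choice of the test link and the matching on those slots of gap $k$ that have coin $0$ and are not link slots of the frame or of $W_0$. This determines the graph, the transcript, $W_0$, and the view of the frame. The unrevealed half-slots are matched uniformly.

Let $r(w)$ be the number of unrevealed half-slots at terminal $w$, and let $r$ be their total on one side. The test link uses an unrevealed slot with endpoints $w,w'$ with probability
\[
\frac{r(w)}{NB}\cdot\frac{r(w')}{r}.
\]
The number of zero coins at a terminal in this gap is binomial with parameters $B$ and $1/2$, and only $O(B^6)$ slots of the gap are excluded as link slots. Hence $\E\sum_w|r(w)-B/2|=O(N\sqrt B)$. So the displayed measure is at expected $\ell_1$-distance $O(B^{-1/2})=O(\eps)$ from the constant $1/(2N^2)$. Given $x=0$, the two terminals are thus $O(\eps)$-close to being uniform, independent, and independent of what was revealed. When $x=0$, all variables in (c) are computed from these choices just as in experiment $0$.
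\end{proof}

\subsection{From Ordinary Edges to the Shortcut}

We now define the fictitious distribution $\cV$. Draw $W\sim P_W$ and independent uniform IDs $u,v$. Independently for each layer $k$, draw $\sigma_k$ from $\sA_k$, conditioned on its terminal having ID $u$ if $k$ is odd and ID $v$ if $k$ is even. Its partner is the other of the two IDs. Then draw all $y_k^0\sim\nu_k^0$ and $y_k^1\sim\nu_k^1$ independently.

For $\chi\in\{0,1\}^L$ put $\mathbf y^\chi=(y_1^{\chi_1},\dots,y_L^{\chi_L})$. Let $\cV_\chi$ extend $\cV$ by drawing $F$ from $\sC(\cdot\mid W,\mathbf y^\chi)$. Write $\mathbf 0=(0,\dots,0)$ and $\mathbf s=(1,0,\dots,0,1)$.

\begin{lemma}\label{lem:move}
\begin{enumerate}
\item[(a)] For $k<L$ and $i\in\{0,1\}$, the law of $(W,\sigma_k,\sigma_{k+1},y_k^i,y_{k+1}^i)$ under $\cV$ is $O(\eps)$-close to that of $(W,\sigma_k,\sigma_{k+1},y_k,y_{k+1})$ in experiment $k$ given $x=i$. Under $\cV$, each of the $2L$ matrices is on average $O(\eps)$-close to uniform given $(W,u,v)$.
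\item[(b)] The laws $\cV_{\mathbf 0}$ and $\cV_{\mathbf s}$ are $O(L^2\eps)$-close.
\item[(c)] Under $\cV_{\mathbf 0}$ we have $\E\,\Delta(h(\mathbf y^{\mathbf 0}),h(\mathbf y^{\mathbf s}))=O(L^3\eps)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The IDs $u,v$ are independent and uniform. So under $\cV$, given $W$, the states $\sigma_k$ and $\sigma_{k+1}$ are independent draws from $\sA_k$ and $\sA_{k+1}$. By Lemma~\ref{lem:decouple}(a,c) and Lemma~\ref{lem:switch}(a), the law of $(W,\sigma_k,\sigma_{k+1})$ is $O(\eps)$-close to its law under $\cL_k$. Both $\cV$ and $\cL_k$ then draw the matrices from the laws $\nu$. Lemma~\ref{lem:switch}(a) gives the first statement of (a), and Lemma~\ref{lem:decouple}(b) gives the second.

Suppose that $\chi_k=\chi_{k+1}=i$, and let $\chi'$ be $\chi$ with these two bits flipped. Consider the tuple
\[
\Xi=\bigl(W,F,\sigma_k,\sigma_{k+1},(y_r^{\chi_r})_{r\ne k,k+1},\,y_k^0,y_{k+1}^0,y_k^1,y_{k+1}^1\bigr).
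\]
Under $\cV$ the layers are independent given $(W,u,v)$. By part (a) and Lemma~\ref{lem:decouple}(b), the law of $(W,\sigma_k,\sigma_{k+1},\mathbf y^\chi)$ is therefore $O(L\eps)$-close to that of $(W,\sigma_k,\sigma_{k+1},\mathbf y)$ in experiment $k$ given $x=i$. Add $F$ using $\sC$, and add the remaining two matrices using $\nu^{1-i}$. Lemmas~\ref{lem:decouple}(b) and~\ref{lem:switch}(a) show that the law of $\Xi$ under $\cV_\chi$ is $O(L\eps)$-close to $\cL_k$. The same argument applies to $\cV_{\chi'}$.

The tuple $\Xi$ determines $u$ and $v$. Given $\Xi$, the other pairs $(\sigma_r,y_r^{1-\chi_r})$ are independent, with laws that depend only on $(W,u,v,y_r^{\chi_r})$. These laws are the same for $\chi$ and $\chi'$. Hence $\cV_\chi$ and $\cV_{\chi'}$ are $O(L\eps)$-close. By Lemma~\ref{lem:switch}(b), under either of them
\begin{equation}\label{eq:step}
\E\,\Delta\bigl(h(\mathbf y^\chi),h(\mathbf y^{\chi'})\bigr)=O(L\eps).
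\end{equation}

Start from $\mathbf 0$, flip the pairs $(1,2),(3,4),\dots,(L-1,L)$, and then flip $(2,3),(4,5),\dots,(L-2,L-1)$. Each of these $L-1$ moves flips two equal bits, and the result is $\mathbf s$. All laws along the way are $O(L^2\eps)$-close to $\cV_{\mathbf 0}$, which proves (b). Each expectation in~\eqref{eq:step} is therefore $O(L^2\eps)$ under $\cV_{\mathbf 0}$. The triangle inequality proves (c).
\end{proof}

It remains to return to the real network.

\begin{theorem}\label{thm:hide}
There is a constant $c>0$ such that the following holds for all large $n$ and all even $L$ with $4\le L\le n^{1/100}$. For every coordinator protocol of cost at most $c\,n^{13/12}/L^9$, the probabilities of output $1$ on $G^-$ and on $G^+$ differ by at most $1/20$.
\end{theorem}
\begin{proof}
By~\eqref{eq:param} the cost is at most $bN/4$, so the lemmas above apply. Run experiment $0$, and let $G^+$ join the terminals of test arms $1$ and $L$. Make these two terminals partners, and put $X=X_{1,L}$. Draw $y_1^1\sim\nu_1^1$ and $y_L^1\sim\nu_L^1$, and let $\mathbf y^+$ be $\mathbf y$ with these two matrices substituted.

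We first check that the law of $(X,y_1,y_L,y_1^1,y_L^1)$ is $O(L\eps)$-close to the corresponding marginal of $\cV_{\mathbf 0}$, in which $y_k^0$ plays the role of $y_k$. Since $L$ is even, layers $1$ and $L$ use the two independent IDs $u$ and $v$. As $\nu^0$ does not depend on the partner, $(\sigma_1,y_1^0)$ and $(\sigma_L,y_L^0)$ are independent given $W$. Their laws are on average $O(\eps)$-close to $\sA_1$ and $\sA_L$, by Lemmas~\ref{lem:move}(a) and~\ref{lem:decouple}(a,c). The middle matrices are independent and nearly uniform given $(W,u,v)$. The comparison now follows from Lemma~\ref{lem:decouple}(a).

Combining it with Lemmas~\ref{lem:balance} and~\ref{lem:move}(a,c), we obtain
\begin{equation}\label{eq:real}
\E\bigl[\Delta(\Lambda_1^0,\Lambda_1^1)+\Delta(\Lambda_L^0,\Lambda_L^1)+\Delta(h(\mathbf y),h(\mathbf y^+))\bigr]=O(L^3\eps).
\end{equation}

Now let the free coins be those of the frame links, together with $z,y$ of test arms $1$ and $L$. Let $\Phi$ again consist of the slots, IDs, sampling choices, and all other coins, and discard unclean outcomes. Given $X$, let $\bar h_i$ be the mean of $h$ when the first and last matrices are drawn from $\nu_1^i\otimes\nu_L^i$.

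By the rectangle property, the true law of $(y_1,y_L)$ given $(\Phi,\Pi)$, and hence given $X$, has density $h/\bar h_0$ with respect to $\nu_1^0\otimes\nu_L^0$. Under $\cV_{\mathbf s}$, the variable $F$ is drawn without using $y_1^0$ or $y_L^0$. There, these two matrices have exactly the law $\nu_1^0\otimes\nu_L^0$ given $X$. By Lemma~\ref{lem:move}(b), the two conditional laws are on average $O(L^2\eps)$-close. As in the proof of Lemma~\ref{lem:switch}(b), it follows that
\[
\E\,\Delta(h(\mathbf y),\bar h_0)=O(L^2\eps).
\]
By~\eqref{eq:real} and the concavity of $\min(1,\cdot)$,
\begin{equation}\label{eq:ratio}
\E\bigl[1-\min(1,\bar h_1/\bar h_0)\bigr]\le\E\,\Delta(h(\mathbf y^+),\bar h_0)=O(L^3\eps).
\end{equation}

Fix $\Phi$ and a transcript $\Pi$ that can occur on $G^-$. The number of settings of the free coins that produce $\Pi$ is $\Lambda_1^0\Lambda_L^0\bar h_0$ on $G^-$. It is $\Lambda_1^1\Lambda_L^1\bar h_1$ on $G^+$. So the total variation distance between the two laws of $(\Phi,\Pi)$ is at most
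\[
O(\eps)+\E\left[1-\min\left(1,\frac{\Lambda_1^1\Lambda_L^1\bar h_1}{\Lambda_1^0\Lambda_L^0\bar h_0}\right)\right]=O(L^3\eps)=O(\gamma),
\]
by~\eqref{eq:real} and~\eqref{eq:ratio}. The output is a function of $(\Phi,\Pi)$. We choose $\gamma$ so that this bound is at most $1/20$.
\end{proof}

By averaging, Theorem~\ref{thm:hide} also holds for protocols with shared randomness.

\section{Message Lower Bounds}\label{sec:messages}

A coordinator can simulate a synchronous network without paying for silent rounds.

\begin{lemma}[cf.~\cite{PPS16}]\label{lem:simulate}
An execution with $\mu$ messages and $n^{O(1)}$ rounds can be simulated in the coordinator model at cost $O((n+\mu)\log n)$. The coordinator learns every message and the round in which it is sent.
\end{lemma}
\begin{proof}
Each player reports the next round in which it would send a message if it received nothing further, or reports that there is none. The coordinator advances to the earliest reported round and collects the messages sent in it. It delivers them together with the round number and the senders' IDs. Only the senders and receivers then update their reports. The initial reports cost $O(n\log n)$, and each message costs $O(\log n)$.
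\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:distance}]
Let $L$ be the smallest even integer that is at least $5\alpha$. For large $n$ we have $L\le n^{1/100}$. The coordinator sends the IDs of the ports to all players and simulates the algorithm, stopping if it exceeds its bounds.

In each case the coordinator can then obtain an estimate of stretch $\alpha$ for the distance between the ports. For sketches, it asks both ports for their neighbor sets. It then knows their complete histories and computes their sketches itself. For a single distance, it asks for the output. For a tree rooted at the entry port, or for a spanner, it collects the output edges. The total cost is $O((n+\mu)\log n)$.

A correct estimate is at least $L+3>5\alpha$ on $G^-$. With probability $1-o(1)$ it is at most $5\alpha$ on $G^+$. So the protocol distinguishes the two with advantage $1/3-o(1)$. Theorem~\ref{thm:hide} gives $(n+\mu)\log n=\Omega(n^{13/12}/\alpha^9)$. Since $9/110<1/12$, the term $n\log n$ is negligible.
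\end{proof}

\subsection{Minimum Spanning Trees}\label{sec:mst}

An algorithm that cannot find shortcuts cannot use them to move information quickly. We apply this to a network made of many copies of $G^+$.

\begin{proof}[Proof of Theorem~\ref{thm:mst}]
Let $n=2q^2+4$, and let $L=\Theta(n^{1/250})$ be even. Take $2q$ independent copies of $G^+$, each on $q$ nodes, with their IDs shifted into disjoint ranges. Form two chains of $q$ copies by joining each exit port to the next entry port. Add an edge $e$ on two new nodes, attached to the beginnings of the two chains, one to each. Attach an edge $f$ to their ends in the same way. With probability $1-o(1)$, all copies are connected and $D=O(q)=O(\sqrt n)$.

Give $f$ weight $3$, give $e$ weight $2$ or $4$, and give all other edges weight $1$. Then $f$ belongs to an MST exactly when $e$ has weight $4$. Suppose that an algorithm uses $\mu\le n^{1+1/250}$ messages and $T\le qL/2$ rounds. Run it with both weights of $e$, using the same random bits.

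A node is \emph{reached} in the first round in which its two histories differ. The endpoints of $e$ are reached at time $0$, and every other reached node has a neighbor that was reached earlier. Stop when an endpoint of $f$ is reached, or after $T$ rounds. A copy is \emph{fast} if by then both its ports have been reached, the exit less than $L$ rounds after the entry. It is \emph{cheap} if its nodes send or receive at most $32\mu/q$ messages in the two executions.

With probability $1/3-o(1)$ both executions succeed, and then an endpoint of $f$ is reached. Tracing back from it, the ports of one chain are reached in order. At most $T/L\le q/2$ copies in this chain are not fast, so at least a quarter of all copies are fast. Each message touches at most two copies, so at most a sixteenth of the copies are not cheap. Thus a uniformly random copy is fast and cheap with probability at least $\frac13\cdot\frac3{16}-o(1)=\frac1{16}-o(1)$.

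Now replace that copy by $G^-$. It can never be fast. Tracing back from its exit port gives a path to $e$ that avoids the endpoints of $f$. This path must cross the copy to its entry port, which takes at least $L+3$ steps.

Given an input drawn from $G^-$ or $G^+$, a coordinator places it at a random position and generates the rest of the network itself. It tells the ports their outside neighbors and simulates both executions as in Lemma~\ref{lem:simulate}, paying only for messages that touch the input copy. It stops as soon as the copy ceases to be cheap, and outputs $1$ if the copy is fast and cheap. Its advantage exceeds $1/20$. Its cost is
\[
O\bigl((q+\mu/q)\log n\bigr)=O\bigl(q\,n^{1/250}\log n\bigr)=o\bigl(q^{13/12}/L^9\bigr),
\]
because $10/250<1/24$. Since $L\le q^{1/100}$, this contradicts Theorem~\ref{thm:hide}.
\end{proof}

\section{Conclusions}

We have shown that knowing the identifiers of one's neighbors, which makes spanning trees cheap, does not make distances cheap. In polynomial time, near-linear communication cannot produce a BFS tree or distance sketches of subpolynomial stretch.

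Our bounds are not known to be tight, and we do not expect the exponent $13/12$ to be optimal. In particular, we have not shown that $\Omega(|E|)$ messages are necessary. It would be interesting to find the right exponent for BFS, and the best stretch that can be achieved with $\tilde O(n)$ messages.

\begin{thebibliography}{AGPV90}

\bibitem[AGPV90]{AGPV90}
B.~Awerbuch, O.~Goldreich, D.~Peleg, and R.~Vainish.
A trade-off between information and communication in broadcast protocols.
{\em J. ACM}, 37(2), 1990.

\bibitem[BEO$^+$13]{BEO13}
M.~Braverman, F.~Ellen, R.~Oshman, T.~Pitassi, and V.~Vaikuntanathan.
A tight bound for set disjointness in the message-passing model.
In {\em FOCS}, 2013.

\bibitem[CT06]{CT06}
T.~Cover and J.~Thomas.
{\em Elements of Information Theory}. Wiley, second edition, 2006.

\bibitem[DDP11]{DDP11}
A.~Das Sarma, M.~Dinitz, and G.~Pandurangan.
Efficient computation of distance sketches in distributed networks.
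arXiv:1112.1210, 2011.

\bibitem[DMP26]{DMP26}
F.~Dufoulon, F.~Magniez, and G.~Pandurangan.
Tight communication bounds for distributed algorithms in the quantum routing model.
arXiv:2602.15529, 2026.

\bibitem[DPP$^+$24]{DPP24}
F.~Dufoulon, S.~Pai, G.~Pandurangan, S.~Pemmaraju, and P.~Robinson.
The message complexity of distributed graph optimization.
In {\em ITCS}, 2024. arXiv:2311.14811.

\bibitem[DPRS24]{DPRS24}
F.~Dufoulon, G.~Pandurangan, P.~Robinson, and M.~Scquizzato.
The singular optimality of distributed computation in LOCAL.
arXiv:2411.07011, 2024.

\bibitem[EN16]{EN16}
M.~Elkin and O.~Neiman.
On efficient distributed construction of near optimal routing schemes.
In {\em PODC}, 2016.

\bibitem[FKN21]{FKN21}
A.~Filtser, M.~Kapralov, and N.~Nouri.
Graph spanners by sketching in dynamic streams and the simultaneous communication model.
In {\em SODA}, 2021.

\bibitem[GK18]{GK18}
M.~Ghaffari and F.~Kuhn.
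Distributed MST and broadcast with fewer messages, and faster gossiping.
In {\em DISC}, 2018.

\bibitem[GP18]{GP18}
R.~Gmyr and G.~Pandurangan.
Time-message trade-offs in distributed algorithms.
In {\em DISC}, 2018.

\bibitem[IKM26]{IKM26}
T.~Izumi, N.~Kitamura, and T.~Masuzawa.
Beating quadratic time--message trade-off in distributed minimum spanning tree construction.
arXiv:2608.30299, 2026.

\bibitem[IW14]{IW14}
T.~Izumi and R.~Wattenhofer.
Time lower bounds for distributed distance oracles.
In {\em OPODIS}, 2014.

\bibitem[KKT15]{KKT15}
V.~King, S.~Kutten, and M.~Thorup.
Construction and impromptu repair of an MST in a distributed network with $o(m)$ communication.
In {\em PODC}, 2015.

\bibitem[LP13]{LP13}
C.~Lenzen and B.~Patt-Shamir.
Fast routing table construction using small messages.
In {\em STOC}, 2013.

\bibitem[Mon08]{Mon08}
A.~Montanari.
Estimating random variables from random sparse observations.
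{\em European Transactions on Telecommunications}, 19(4), 2008.

\bibitem[PPS16]{PPS16}
G.~Pandurangan, D.~Peleg, and M.~Scquizzato.
Message lower bounds via efficient network synchronization.
In {\em SIROCCO}, 2016.

\bibitem[PVZ12]{PVZ12}
J.~Phillips, E.~Verbin, and Q.~Zhang.
Lower bounds for number-in-hand multiparty communication complexity, made easy.
In {\em SODA}, 2012.

\bibitem[Rob21]{Rob21}
P.~Robinson.
The local information cost of distributed graph spanners.
arXiv:2003.09895. Short version in {\em SODA}, 2021.

\bibitem[Rob23]{Rob23}
P.~Robinson.
Distributed sketching lower bounds for $k$-edge connected spanning subgraphs, BFS trees, and LCL problems.
In {\em DISC}, 2023.

\bibitem[RT12]{RT12}
P.~Raghavendra and N.~Tan.
Approximating CSPs with global cardinality constraints using SDP hierarchies.
In {\em SODA}, 2012.

\bibitem[TZ05]{TZ05}
M.~Thorup and U.~Zwick.
Approximate distance oracles.
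{\em J. ACM}, 52(1):1--24, 2005.

\end{thebibliography}

\end{document}
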